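\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\widehat H}
\newcommand{\dm}{\,d\mathfrak m}
\newcommand{\Q}{\mathcal Q}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp stability of the $2+2$ fermionic system]{The $2+2$ fermionic system with point interactions: sharp stability via extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two fermions of one species and two of another in three dimensions, with a zero-range interaction between the species. We prove that, for every scattering length, the energy is bounded from below if and only if the ratio of the larger mass to the smaller one is at most $M_*\approx13.607$, the threshold of the three-body Efimov effect. In particular, the system has no four-body Efimov effect in this range. This settles a problem of Moser and Seiringer, who proved stability up to the ratio $1.73$, and confirms a numerical prediction of Endo and Castin.

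We write the nonlocal terms of the energy as traces of local problems in four and six dimensions. These problems have the same radial Bessel operator, which gives an exact identity for the three-body energy and bounds on its scattering form at the critical mass. A parity argument then shows that the critical three-body channel is only weakly coupled to the exchange of two pairs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

Consider four fermions in $\R^3$, two of each of two species, with the formal Hamiltonian
\begin{equation}\label{formal}
H=-a\sum_{i=1}^2\Delta_{\mathbf r_i}-b\sum_{j=1}^2\Delta_{\mathbf r'_j}
+g\sum_{i,j=1}^2\delta(\mathbf r_i-\mathbf r'_j),
\qquad a,b>0,\quad a+b=1.
\end{equation}
The mass ratio is $b/a$, and the condition $a+b=1$ only fixes the unit of energy. The interaction is defined by a quadratic form $F_\alpha$, recalled in Section~\ref{S:form}. The system is called \emph{stable} if $F_\alpha$ is bounded from below. In this paper we find all the mass ratios for which it is stable.

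Stability fails when the ratio of the larger mass to the smaller one exceeds $M_*\approx13.607$, because three of the particles already collapse. Moser and Seiringer \cite{MS18} proved stability for ratios up to about $1.73$. They left open the remaining range, and in particular the question whether the threshold for four particles equals the one for three. We show that it does.

Our method comes from a paper on a different subject. Garofalo and Staffilani \cite{GS} study Cauchy problems with memory for $\mathcal L^s=(\partial_t-i\Delta)^s$. They lift the datum to a solution of a local equation with one more variable. A Mellin transform then gives an exact identity between a nonlocal quadratic form of the datum and a norm of the lifting, and this identity carries estimates from the local problem to the nonlocal one. They note that $\mathcal L^{1/2}$ is the inverse pair propagator of the unitary Fermi gas, but they do not consider stability. We apply the same plan to the nonlocal form that describes the contacts in \eqref{formal}.

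\subsection{Physics background}

In a dilute and cold mixture of two fermionic species, the range of the forces is negligible. The interaction reduces to the Bethe--Peierls condition: the wave function behaves like a multiple of $1/r-1/a_{\rm s}$ as the distance $r$ between two unlike particles tends to zero. Here $a_{\rm s}$ is the scattering length. At unitarity, $a_{\rm s}=\infty$, the model has no length scale. A single state of negative energy can then be rescaled to one of arbitrarily negative energy. For forces of small positive range, this collapse appears as the Efimov effect \cite{Ef}.

For two identical heavy fermions and one light particle, the attraction mediated by the light particle competes with the centrifugal barrier imposed by the Pauli principle. The attraction prevails, in the $p$-wave, exactly when the mass ratio exceeds $M_*$; see \cite{Ef,Pe}. A fourth particle can lower the threshold. For three heavy fermions and one light particle, Castin, Mora and Pricoupenko \cite{CMP} found numerically a four-body Efimov effect above the ratio $13.384$. For the $2+2$ system, the computations of Endo and Castin \cite{EC} showed no such effect.

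\subsection{The contact form}\label{S:form}

We work in momentum variables and write $\Hh^\sigma(\R^n)$ for the Fourier image of the Sobolev space $H^\sigma(\R^n)$. Let
\[
h=a(|p_1|^2+|p_2|^2)+b(|q_1|^2+|q_2|^2).
\]
A \emph{charge} is a function $\xi(k,p,q)$ in $\Hh^{1/2}(\R^9)$. Here $k$ is the momentum of a pair in contact, and $p,q$ are the momenta of the other two particles. For $\mu>0$ we set
\[
\xi_{ij}=\xi(p_i+q_j,\,p_{3-i},\,q_{3-j}),\qquad
G_\mu\xi=\frac1{h+\mu}\sum_{i,j=1}^2(-1)^{i+j}\xi_{ij},
\]
and
\begin{equation}\label{T}
T_\mu(\xi)=\int_{\R^9}\sqrt{ab|k|^2+a|p|^2+b|q|^2+\mu}\ |\xi|^2
+\frac1{2\pi^2}\int_{\R^{12}}\frac{\overline{\xi_{11}}\,(\xi_{21}+\xi_{12}-\xi_{22})}{h+\mu}.
\end{equation}
The domain of $F_\alpha$ consists of the functions $\Psi=\varphi+G_\mu\xi$, where $\xi$ is a charge and $\varphi\in\Hh^1(\R^{12})$ is antisymmetric in $(p_1,p_2)$ and in $(q_1,q_2)$. On this domain,
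\begin{equation}\label{F}
F_\alpha(\Psi)=\int_{\R^{12}}(h+\mu)|\varphi|^2-\mu\|\Psi\|^2
+8\pi^2\bigl(T_\mu(\xi)+\alpha\|\xi\|^2\bigr),\qquad \alpha=-1/a_{\rm s}\in\R .
\end{equation}
Up to the choice of units, this is the Ter-Martirosyan--Skornyakov form of \cite{DFT,FT}, as written in \cite[Section~2]{MS18}. We take three facts from these sources. The decomposition of $\Psi$ is unique, $F_\alpha$ and its domain do not depend on $\mu$, and $T_\mu$ is a bounded quadratic form on $\Hh^{1/2}(\R^9)$.

The square root in \eqref{T} is a stationary version of $\mathcal L^{1/2}$. Indeed, for $E>0$,
\[
\mathcal L^{1/2}(e^{iEt}u)=e^{i\pi/4}e^{iEt}\sqrt{E-\Delta}\,u .
\]

\subsection{Main results}\label{S:main}

Let $\omega_*$ be the unique solution in $(0,\pi/2)$ of
\begin{equation}\label{crit}
\tan\omega-\omega=\frac\pi2\sin^2\omega,
\end{equation}
and put $b_*=\sin\omega_*$. The three-body threshold is $M_*=b_*/(1-b_*)$. Thus $\max\{a,b\}\le b_*$ if and only if $M_*^{-1}\le b/a\le M_*$.

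\medskip
\noindent\textbf{Theorem A} (Theorems~\ref{T:lower} and~\ref{T:stability}).
{\itshape Let $\alpha\in\R$.
\begin{enumerate}
\item[$(i)$] If $M_*^{-1}\le b/a\le M_*$, then for every charge $\xi$ and every $\mu>0$,
\begin{equation}\label{main}
T_\mu(\xi)\ge\frac{\sqrt\mu}{100}\,\|\xi\|^2 .
\end{equation}
The form $F_\alpha$ is closable, and
\[
F_\alpha(\Psi)\ge-10^4\,\bigl(\min\{\alpha,0\}\bigr)^2\,\|\Psi\|^2 .
\]
\item[$(ii)$] For every other mass ratio, $F_\alpha$ is unbounded from below.
\end{enumerate}\par}
\medskip

Part $(i)$ is the new result. Part $(ii)$ is a known consequence of the three-body instability \cite{CDFMT,MS18}, and we include its short proof for completeness.

\begin{remark}
In the range of part $(i)$, endpoints included, the closure of $F_\alpha$ defines a self-adjoint Hamiltonian that is bounded from below. At unitarity it is nonnegative, so there is no four-body Efimov effect. The constant $100$ is not optimal. The theorem makes no claim about more than four particles.
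\end{remark}

All the terms in \eqref{T} are built from two operators on functions of $x\in\R^3$. For $E>0$ and $0\le\beta<1$, they are
\begin{equation}\label{SA}
S_Ef=\sqrt{|x|^2+E}\,f,\qquad
A_{\beta,E}f(x)=\frac1{2\pi^2\sqrt{1-\beta^2}}\int_{\R^3}
\frac{f(x')\,dx'}{|x|^2+|x'|^2+2\beta x\cdot x'+(1-\beta^2)E}.
\end{equation}
Expand the inverse Fourier transform of $f$ in orthonormal spherical harmonics, and apply the Kontorovich--Lebedev transform to the radial factors:
\begin{equation}\label{tilde}
\check f(R)=\frac1{|R|}\sum_{\ell,m}\phi_{\ell m}(|R|)\,\mathcal Y_{\ell m}\Bigl(\frac R{|R|}\Bigr),
\qquad
\tilde f_{\ell m}(\tau)=\int_0^\infty K_{i\tau}(\sqrt E\,r)\,\phi_{\ell m}(r)\,\frac{dr}r .
\end{equation}
Here $K_{i\tau}$ is the Macdonald function. We write $d\mathfrak m=2\pi^{-2}\tau\sinh(\pi\tau)\,d\tau$ on $(0,\infty)$.

\medskip
\noindent\textbf{Theorem B} (Theorem~\ref{T:identity}).
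{\itshape There are explicit nonnegative functions $\lambda_\ell(\tau)$ and $\nu^\beta_\ell(\tau)$, independent of $E$, such that for every $f\in\Hh^{1/2}(\R^3)$
\[
\langle f,S_Ef\rangle=\sum_{\ell,m}\int\lambda_\ell|\tilde f_{\ell m}|^2\dm,
\qquad
\langle f,A_{\beta,E}f\rangle=\sum_{\ell,m}(-1)^\ell\int\nu^\beta_\ell|\tilde f_{\ell m}|^2\dm .
\]\par}
\medskip

Thus the exchange operator $A_{\beta,E}$ is attractive only on odd functions. For $\beta=b_*$ we define the \emph{scattering form} of this attraction by
\begin{equation}\label{Theta}
\Theta_E[f]=\sum_{\ell\text{ odd},\,m}\int\frac{\lambda_\ell\,\nu_\ell^{b_*}}{\lambda_\ell-\nu_\ell^{b_*}}\,|\tilde f_{\ell m}|^2\dm\ \in[0,\infty].
\end{equation}
Because the mass ratio is critical, the symbol with $\ell=1$ has a double pole at $\tau=0$. The next theorem controls this pole.

\medskip
\noindent\textbf{Theorem C} (Theorem~\ref{T:three}).
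{\itshape Let $f\in\Hh^{1/2}(\R^3)$, and let $f_{\rm odd}$ be its odd part. Then
\[
\Theta_E[f]\le\frac{14}E\int_{\R^3}\frac{|\check f_{\rm odd}(R)|^2}{|R|^3}\,dR,
\qquad
\Theta_E[f]\le\frac{1.63}E\int_{\R^3}|x|\,(|x|^2+E)\,|f(x)|^2\,dx .
\]\par}
\medskip

Now fix the total momentum, and let $\xi$ be even in the six remaining variables. The square root and the term with $\xi_{22}$ in \eqref{T} then take the form $\langle\xi,(S-B)\xi\rangle$, where $S$ is a multiplication operator and $B\ge0$ exchanges the two pairs. Completing the square gives
\begin{equation}\label{square}
\langle\xi,(S-B)\xi\rangle=\langle\xi-f,S(\xi-f)\rangle+\Q,
\qquad f=S^{-1}B\xi,\qquad \Q=\langle\xi,B\xi\rangle-\langle f,Sf\rangle .
\end{equation}
Let $\Theta[f]$ denote the form \eqref{Theta}, integrated over the momentum of the light particle that is not in contact.

\medskip
\noindent\textbf{Theorem D} (Lemma~\ref{L:pairs} and Theorem~\ref{T:overlap}).
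{\itshape Let $b=b_*$, and let $\xi$ be even. Then $\Q\ge\sqrt\mu\,\|f\|^2$ and $\Theta[f]\le0.65\,\Q$.\par}

\subsection{Outline of the proofs}

For a fixed charge, $T_\mu$ is a concave function of $b$. By the symmetry between the species, it is enough to treat $b=b_*$.

At this mass ratio, two terms of \eqref{T} each need the whole of the square root. The exchange of the heavy fermions is critical because $b=b_*$. The exchange of the two pairs is critical for all masses, because the second pair is resonant too. So we cannot give each term a fixed fraction of the square root. Instead, we estimate the heavy exchange against the square in \eqref{square}. The cost is $\Theta[f]$, and it must be paid by the remainder $\Q$.

To estimate $\Theta$, we write $S_E^{-1}$ as the trace of a Green function in $\R^4$, and $A_{\beta,E}$ as the trace of a Green function in $\R^6$. In polar coordinates both problems contain the same Bessel operator
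\begin{equation}\label{K}
\mathcal K=-(r\partial_r)^2+Er^2 .
\end{equation}
This gives Theorem B. We then bound the symbol in \eqref{Theta} by $14/\tau^2$, and the local inequality $\mathcal K\ge Er^2$ gives Theorem C.

Parity supplies the needed smallness. The exchange of two pairs is attractive only for even $\xi$. In that case $f$ is even in the relative momentum of the two pairs. On the other hand, $\Theta$ sees only the part of $f$ that is odd in a three-body Jacobi momentum. These two momenta differ by a rotation through an angle $\vartheta$ with $\tan^2\vartheta=1/(2M_*)<0.037$, and this leads to Theorem D. The exchange of the light fermions is weak, and it fits in the margin that remains.

\subsection{Earlier work on point interactions}

The equation for the charges goes back to Skornyakov and Ter-Martirosyan \cite{STM}. The quadratic form was introduced by Dell'Antonio, Figari and Teta \cite{DFT}; see also Finco and Teta \cite{FT}. Correggi, Dell'Antonio, Finco, Michelangeli and Teta \cite{CDFMT} proved that $M_*$ is the exact stability threshold of the $2+1$ form. Moser and Seiringer \cite{MS17} proved stability of the $N+1$ system in a range of masses independent of $N$.

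The closest work is \cite{MS18}. There the exchange of two pairs is first absorbed by a Schur test, and what is left of the square root is shared between the other two exchange terms. The authors observe that this approach cannot go beyond the ratio $7.189$. Numerical studies of the $2+2$ system are in \cite{EC,MP}.

Several ingredients of our proof are borrowed. The extension for a square root is the classical case of \cite{CS}, and the plan of combining it with an exact identity in the scale variable follows \cite{GS}. Theorem B is a version for quadratic forms of the hyperspherical separation of Efimov \cite{Ef}; see \cite{WC}, and \cite{MF,GME} for related diagonalizations. The power series proof of monotonicity in $\ell$ follows \cite{CDFMT}. The Schur weight in Lemma~\ref{L:pairs} belongs to the family used in \cite{MS18}. Replacing an interaction by its scattering form is the idea of Faddeev's method \cite{Fa}. What is new here is Theorems C and D, and their use to reach the critical mass.

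\subsection{Notation}
\begin{itemize}
\item The Fourier transform is unitary, and $\check f(R)$ is the inverse transform of $f(x)$.
\item $\|\cdot\|$ is always an $L^2$ norm, and $A[f]=\langle f,Af\rangle$ for a symmetric operator $A$.
\item $P_\ell$ is the Legendre polynomial of degree $\ell$.
\item Decimal constants in inequalities are rigorous bounds. They come from evaluating elementary functions at finitely many points.
\end{itemize}

\subsection{Organization of the paper}

Section~\ref{S:jacobi} writes $T_\mu$ in Jacobi momenta and reduces the problem to the critical mass. Section~\ref{S:ext} constructs the extensions and proves Theorem B. Section~\ref{S:three} proves Theorem C and estimates the exchange of the light fermions. Section~\ref{S:pairs} proves Theorem D, and Section~\ref{S:stab} proves Theorem A. The appendix, Section~\ref{S:app}, contains the Bessel identities, the bounds on the critical parameters, and two spherical averages.

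\section{The contact form in Jacobi momenta}\label{S:jacobi}

The form $T_\mu$ preserves the total momentum $\Pi=k+p+q$. At fixed $\Pi$, substitute $p_i\to p_i+\frac b2\Pi$ and $q_j\to q_j+\frac a2\Pi$. This gives the form with total momentum zero, with $\mu$ replaced by $\mu+\frac{ab}2|\Pi|^2\ge\mu$. It therefore suffices to prove \eqref{main}, for every $\mu>0$, for the form at total momentum zero. We denote that form by $\mathfrak t$. It acts on functions $\xi(p,q)$ in $\Hh^{1/2}(\R^6)$, with $k=-p-q$.

We use three systems of coordinates on $\R^6$:
\begin{equation}\label{frames}
\begin{aligned}
x&=\sqrt{1-b^2}\,\Bigl(p+\frac{b\,q}{1+b}\Bigr), &\qquad y&=\sqrt{\frac{2b}{1+b}}\ q,\\
v&=\sqrt{1-a^2}\,\Bigl(q+\frac{a\,p}{1+a}\Bigr), & w&=\sqrt{\frac{2a}{1+a}}\ p,\\
X&=\sqrt{2ab}\,(p+q), & Y&=bq-ap .
\end{aligned}
\end{equation}
Let $S$ be the square root in \eqref{T}. Using $a+b=1$, one checks that
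\[
S^2=|x|^2+|y|^2+\mu=|v|^2+|w|^2+\mu=|X|^2+|Y|^2+\mu .
\]
So the three systems are related by orthogonal maps. We use the measure $dx\,dy$, which is a constant multiple of $dp\,dq$. The first and third systems are related by
\begin{equation}\label{rot}
X=x\cos\vartheta+y\sin\vartheta,\qquad Y=-x\sin\vartheta+y\cos\vartheta,
\qquad \delta:=\tan\vartheta=\sqrt{\frac a{2b}} .
\end{equation}

Let $A_b$ be the operator $A_{b,E}$ acting in $x$ at fixed $y$, with $E=|y|^2+\mu$. Let $A_a$ be $A_{a,E}$ acting in $v$ at fixed $w$, with $E=|w|^2+\mu$. Let $B$ be $A_{0,E}$ acting in $Y$ at fixed $X$, with $E=|X|^2+\mu$. Finally, let $\mathcal P\xi(p,q)=\xi(-p,-q)$.

\begin{lemma}\label{L:jacobi}
The parity $\mathcal P$ commutes with $S$, $A_b$, $A_a$ and $B$, and
\begin{equation}\label{t}
\mathfrak t[\xi]=S[\xi]+A_b[\xi]+A_a[\xi]-\langle\xi,B\mathcal P\xi\rangle .
\end{equation}
\end{lemma}

\begin{proof}
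The first assertion is clear from \eqref{SA}. For the second, let $(p,q)$ be the argument of $\xi_{11}$ in \eqref{T}, and mark the argument of the other factor with primes.

For $\xi_{21}$ we have $y'=y$ and
\[
h=a|p|^2+a|p'|^2+b|p+p'+q|^2+b|q|^2=\frac{|x|^2+|x'|^2+2b\,x\cdot x'}{1-b^2}+|y|^2 .
\]
Since $dp'=(1-b^2)^{-3/2}dx'$, this term is $A_b[\xi]$. Interchanging the species, we see that $\xi_{12}$ gives $A_a[\xi]$.

For $\xi_{22}$ we have $X'=-X$ and $h=|X|^2+|Y|^2+|Y'|^2$, and $dq'=dY'$ at fixed $X'$. The kernel is even in $Y'$, so we may replace $\xi(-X,Y')$ by $\xi(-X,-Y')$. This gives the last term of \eqref{t}.
\end{proof}

\begin{lemma}[Reduction to the critical mass]\label{L:concave}
If \eqref{main} holds for $b=b_*$, then it holds for $1-b_*\le b\le b_*$.
\end{lemma}

\begin{proof}
Interchanging the species gives \eqref{main} for $b=1-b_*$. By density, it now suffices to show that $T_\mu(\xi)$ is concave in $b$ for each $\xi\in C_c^\infty(\R^9)$. We claim that
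\begin{equation}\label{cutoff}
T_\mu(\xi)=\lim_{L\to\infty}\Bigl(\frac{2L}\pi\|\xi\|^2
-\frac1{8\pi^2}\int_{\R^{12}}\frac1{h+\mu}\Bigl|\sum_{i,j}(-1)^{i+j}\mathbf 1_{\{|p_i-q_j|\le2L\}}\,\xi_{ij}\Bigr|^2\Bigr).
\end{equation}
Expand the square. The products of two different $\xi_{ij}$ have compact support, and for large $L$ they give the second integral in \eqref{T}.

The four diagonal terms are equal. In the first one put $u=\frac12(p_1-q_1)$ and $u_0=\frac12(a-b)k$, so that $h+\mu=|u+u_0|^2+S^2$. Uniformly on the support of $\xi$,
\[
\frac1{2\pi^2}\int_{|u|\le L}\frac{du}{|u+u_0|^2+S^2}=\frac{2L}\pi-S+O(L^{-1}).
\]
For $u_0=0$ this is a direct computation. Translating the ball adds and removes sets of equal volume $O(L^2)$, on which the integrand is $L^{-2}+O(L^{-3})$. This proves \eqref{cutoff}.

Since $h+\mu$ is positive and affine in $b$, the expression under the limit in \eqref{cutoff} is concave in $b$. Hence so is $T_\mu(\xi)$.
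\end{proof}

\section{The extension and the radial energy identity}\label{S:ext}

In this section we identify $S_E^{-1}$ and $A_{\beta,E}$ with traces of local problems, and we diagonalize the two operators together.

\subsection{The two liftings}

Let $E=1$. Given a function $j(x)$, let $V(R,\zeta)$ be the decaying solution of
\[
(1-\Delta)V=0\quad\text{in }\R^3\times(0,\infty),\qquad -\partial_\zeta V(R,0)=\check j(R).
\]
Its Fourier transform in $R$ is $e^{-\zeta S_1}S_1^{-1}j$, so its trace is $S_1^{-1}j$. Therefore, in position variables, the kernel of $S_1^{-1}$ is twice the Green function of $1-\Delta$ in $\R^4$:
\begin{equation}\label{ker4}
S_1^{-1}(R,R')=\frac{K_1(\varrho)}{2\pi^2\varrho},\qquad \varrho=|R-R'| .
\end{equation}

Next, let $U(R_1,R_2)$ be the tempered solution of
\[
(1-\Delta)U=4\pi\check f(R_1)\,\delta_0(R_2)\quad\text{in }\R^6,
\]
where $\delta_0$ is the Dirac mass. Its Fourier transform is $4\pi(2\pi)^{-3/2}f(k_1)/(1+|k_1|^2+|k_2|^2)$. Restrict $U$ to the points $(-\beta R,\sqrt{1-\beta^2}\,R)$. The frequency dual to $R$ is $x=-\beta k_1+\sqrt{1-\beta^2}\,k_2$. Eliminating $k_2$, we find that the Fourier transform of this trace is $A_{\beta,1}f$. The Green function of $1-\Delta$ in $\R^6$ is $K_2(\varrho)/(8\pi^3\varrho^2)$, so
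\begin{equation}\label{ker6}
A_{\beta,1}(R,R')=\frac{K_2(\varrho)}{2\pi^2\varrho^2},\qquad \varrho^2=|R|^2+|R'|^2+2\beta R\cdot R' .
\end{equation}

\subsection{The symbols}

For $z=\cos\gamma\in(-1,1)$ and $\tau\ge0$, let
\begin{equation}\label{Omega}
\Omega(z,\tau)=\frac{\sinh((\pi-\gamma)\tau)}{\sin\gamma\,\sinh(\pi\tau)}
=\frac1{2\pi}\int_\R\frac{e^{i\tau t}\,dt}{\cosh t-z}.
\end{equation}
The second expression follows from the residue theorem. We define
\begin{equation}\label{symbols}
\frac1{\lambda_\ell(\tau)}=\int_{-1}^1P_\ell(z)\,\Omega(z,\tau)\,dz,
\qquad
\nu^\beta_\ell(\tau)=\int_{-1}^1P_\ell(z)\,(\partial_z\Omega)(\beta z,\tau)\,dz .
\end{equation}

\begin{lemma}\label{L:symbols}
We have $1/\lambda_\ell>0$ and $\nu_\ell^\beta\ge0$, with $\nu_\ell^\beta>0$ if $\beta>0$. Both $1/\lambda_\ell$ and $\nu^\beta_\ell$ are largest at $\tau=0$, and neither increases when $\ell$ is replaced by $\ell+2$. Moreover $\lambda_0(0)=2/\pi$ and, for $\beta=\sin\omega$,
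\begin{equation}\label{pwave}
\lambda_1(\tau)=\frac{1+\tau^2}{\tau}\tanh\frac{\pi\tau}2,
\qquad
\nu_1^\beta(\tau)=\frac{\tan\omega\,\cosh(\omega\tau)-\tau^{-1}\sinh(\omega\tau)}{\beta^2\cosh(\pi\tau/2)} .
\end{equation}
Finally, $\nu_1^\beta(0)$ is strictly increasing in $\beta$, and for odd $\ell\ge3$
\begin{equation}\label{small}
\nu_1^\beta(0)\le\frac\beta{3(1-\beta^2)^{3/2}},\qquad \nu_\ell^\beta(0)\le\nu_1^\beta(0)-\frac\beta3 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Omega}, $\Omega=\sum_{n\ge0}\Omega_n(\tau)z^n$, where
\[
\Omega_n(\tau)=\frac1{2\pi}\int_\R \frac{e^{i\tau t}\,dt}{\cosh^{n+1}t}.
\]
The Fourier transform of $1/\cosh$ is positive, and so are its convolution powers. Hence $0<\Omega_n(\tau)\le\Omega_n(0)$.

The moment $J_{\ell n}=\int_{-1}^1P_\ell(z)z^n\,dz$ is positive if $n-\ell$ is even and nonnegative, and it is zero otherwise. In the first case $J_{\ell+2,n}=\frac{n-\ell}{n+\ell+3}J_{\ell n}$. The assertions on signs and monotonicity now follow from
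\[
\frac1{\lambda_\ell}=\sum_nJ_{\ell n}\Omega_n,\qquad \nu_\ell^\beta=\sum_n(n+1)J_{\ell n}\Omega_{n+1}\,\beta^n .
\]
The term $n=1$ of $\nu_1^\beta(0)$ equals $\beta/3$, and this term is absent for $\ell\ge3$. This gives the second inequality in \eqref{small}.

The values of $\lambda_0(0)$ and $\lambda_1$ follow by integrating in $\gamma$. For $\nu_1^\beta$, integrate by parts in \eqref{symbols} and use
\[
\Omega(\sin\theta,\tau)+\Omega(-\sin\theta,\tau)=\frac{\cosh(\theta\tau)}{\cos\theta\,\cosh(\pi\tau/2)} .
\]
In particular,
\[
\nu_1^\beta(0)=\frac{\tan\omega-\omega}{\beta^2}=\frac1{\beta^2}\int_0^\beta\frac{z^2\,dz}{(1-z^2)^{3/2}},
\]
which gives the first inequality in \eqref{small}.
\end{proof}

Since $\lambda_1(0)=\pi/2$, equation \eqref{crit} says that $\nu_1^{b_*}(0)=\lambda_1(0)$. The lemma shows that its solution is unique.

\subsection{The identity}

\begin{theorem}[Radial energy identity]\label{T:identity}
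Let $E>0$ and $0\le\beta<1$. For $f\in\Hh^{1/2}(\R^3)$,
\begin{equation}\label{identity}
S_E[f]=\sum_{\ell,m}\int\lambda_\ell|\tilde f_{\ell m}|^2\dm,
\qquad
A_{\beta,E}[f]=\sum_{\ell,m}(-1)^\ell\int\nu^\beta_\ell|\tilde f_{\ell m}|^2\dm .
\end{equation}
Every family $(\tilde f_{\ell m})$ for which the first sum is finite comes from some $f\in\Hh^{1/2}(\R^3)$. Moreover,
\begin{equation}\label{plancherel}
\sum_{\ell,m}\int|\tilde f_{\ell m}|^2\dm=\int_{\R^3}\frac{|\check f|^2}{|R|}\,dR .
\end{equation}
\end{theorem}

\begin{proof}
By scaling we may take $E=1$. We work in position variables. Let $\mathcal U$ send the function $|R|^{-3/2}\sum\phi_{\ell m}\mathcal Y_{\ell m}$ to the family of Kontorovich--Lebedev transforms of the $\phi_{\ell m}$. By Section~\ref{S:bessel}, $\mathcal U$ is unitary from $L^2(\R^3)$ onto $\bigoplus L^2(d\mathfrak m)$. We have $\tilde f=\mathcal U|R|^{-1/2}\check f$, which gives \eqref{plancherel}.

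Consider first finite sums with $\phi_{\ell m}\in C_c^\infty(0,\infty)$. By the Funk--Hecke formula, a kernel that depends on $r=|R|$, $r'=|R'|$ and the cosine $z$ of the angle between $R$ and $R'$ acts on the wave $\ell$ through its integral against $2\pi P_\ell(z)\,dz$. Apply this to \eqref{ker4} and \eqref{ker6}, and insert the identities \eqref{KK}. The order of integration may be changed, since $0<\Omega(z,\tau)\le\Omega(z,0)$ and $\Omega(\cdot,0)$ is integrable. We find that $\mathcal U$ carries
\[
|R|^{-1/2}S_1^{-1}|R|^{-1/2}\ \text{ to }\ \frac1{\lambda_\ell},
\qquad\quad
|R|^{1/2}A_{\beta,1}|R|^{1/2}\ \text{ to }\ (-1)^\ell\nu^\beta_\ell .
\]

In particular, $Z=\mathcal U|R|^{-1/2}S_1^{-1/2}$ is bounded and $ZZ^*=\lambda^{-1}$, where $\lambda$ denotes multiplication by $\lambda_\ell(\tau)$. Both $Z$ and $Z^*$ are injective. By the polar decomposition, $\lambda^{1/2}Z$ is unitary. Applying it to $S_1^{1/2}f$, we obtain the first identity in \eqref{identity} and the assertion on the range.

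The second identity has been proved on a dense subspace of $\Hh^{1/2}$. Its right side is continuous on $\Hh^{1/2}$, because the $\nu_\ell^\beta$ are uniformly bounded and $\lambda_\ell\ge2/\pi$. Its left side is continuous too: the kernel in \eqref{SA} is at most $C/(|x|^2+|x'|^2)$, and the Schur test with weight $|x|^{-2}$ applies.
\end{proof}

The identity converts local inequalities for the operator \eqref{K} into inequalities for $f$.

\begin{corollary}\label{C:hardy}
For $f\in\Hh^{1/2}(\R^3)$,
\begin{equation}\label{hardy}
\|\tau\tilde f\|^2\ge E\int_{\R^3}|R|\,|\check f|^2\,dR,\qquad \|\tau\tilde f\|^2\ge\sqrt E\,\|f\|^2 .
\end{equation}
In addition,
\begin{equation}\label{kato}
\int\frac{|\check f|^2}{|R|}\,dR\le\frac\pi2\int|x|\,|f|^2dx,
\qquad\text{and}\qquad
\int\frac{|\check f|^2}{|R|}\,dR\le\frac2\pi\int|x|\,|f|^2dx\quad\text{if $f$ is odd}.
\end{equation}
\end{corollary}

\begin{proof}
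The number $\|\tau\tilde f\|^2$ is the sum of the forms $\mathcal K[\phi_{\ell m}]$ in $L^2(dr/r)$. Clearly $\mathcal K\ge Er^2$. Also
\[
\mathcal K-\sqrt E\,r=(-r\partial_r+\sqrt E\,r)(r\partial_r+\sqrt E\,r)\ge0 .
\]
These two facts give \eqref{hardy}. By Lemma~\ref{L:symbols}, $\lambda_\ell\ge2/\pi$ for all $\ell$, and $\lambda_\ell\ge\pi/2$ for odd $\ell$. Combine this with \eqref{identity} and \eqref{plancherel}, and let $E\to0$, to obtain \eqref{kato}.
\end{proof}

The bounds \eqref{kato} are Kato's inequality and its known improvement for odd functions.

\section{The three-body terms at the critical mass}\label{S:three}

In this section and the next, $b=b_*$ and $a=1-b_*$. We use freely the numerical bounds \eqref{num1} and \eqref{num2} of the appendix.

\subsection{Exchange of the heavy fermions}

Write $\nu_\ell=\nu_\ell^{b_*}$ and $\sigma_\ell=1/\nu_\ell-1/\lambda_\ell$. The symbol in \eqref{Theta} is $1/\sigma_\ell$.

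\begin{lemma}\label{L:sigma}
For every odd $\ell$ and every $\tau\ge0$,
\[
\sigma_\ell(\tau)\ge\frac{\tau^2}{14},\qquad \lambda_\ell(\tau)^2\sigma_\ell(\tau)\ge\frac{\tau^2}{2.55}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{L:symbols} it suffices to treat $\ell=1$. We drop the index and write $\omega=\omega_*$.

\smallskip
\noindent\underline{Step 1}. We show that
\begin{equation}\label{nu}
\frac1\nu\ge\frac2\pi\,(1+0.085\,\tau^2).
\end{equation}
By \eqref{crit} and \eqref{pwave},
\[
\frac2\pi\,\nu\cosh\frac{\pi\tau}2=\sum_{n\ge0}c_n\frac{(\pi\tau/2)^{2n}}{(2n)!},
\qquad
c_n=\Bigl(\frac{2\omega}\pi\Bigr)^{2n}\Bigl(1+\frac{2n}{2n+1}\cdot\frac{2\omega}{\pi b^2}\Bigr).
\]
We have $(2\omega/\pi)^2<0.583$ and $2\omega/(\pi b^2)<0.881$. Hence
\[
c_0=1,\quad c_1<0.926,\quad c_2<0.58,\quad c_3<0.373,\quad c_n<1.881\,(0.583)^n .
\]
Note that $0.085\cdot4/\pi^2<0.0345$. Comparing Taylor coefficients, we see that \eqref{nu} follows from
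\[
c_n+0.0345\cdot2n(2n-1)\,c_{n-1}\le1\qquad(n\ge1).
\]
For $n=1,2,3$ the left side is less than $0.996$, $0.964$ and $0.974$. For $n\ge4$ it is less than
\[
1.881\,(0.583)^{n-1}\bigl(0.583+0.0345\cdot2n(2n-1)\bigr).
\]
This is less than $0.94$ at $n=4$. It decreases for $n\ge4$, because $0.583\cdot\frac{90}{56}<1$.

\smallskip
\noindent\underline{Step 2}. The partial fraction expansion of $\coth$ gives
\begin{equation}\label{pf}
\frac2\pi-\frac1\lambda=\frac{4\tau^2}\pi\sum_{n\ge1}\frac1{(4n^2-1)(\tau^2+4n^2)} .
\end{equation}
So $\lambda$ is increasing, and $\tau^{-2}(2/\pi-1/\lambda)$ is decreasing. We have $1/\lambda(5)<0.1924$. For $\tau\le5$, \eqref{nu} and \eqref{pf} therefore give
\[
\sigma\ge\Bigl(\frac{0.17}\pi+\frac{2/\pi-0.1924}{25}\Bigr)\tau^2\ge0.0718\,\tau^2\ge\frac{\tau^2}{14}.
\]
For $\tau\ge5$, formula \eqref{pwave} gives $\nu\le3e^{-0.37\tau}$. Hence $\tau^2\nu\le3\bigl(2/(0.37e)\bigr)^2<12$, and
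\[
\sigma\ge\Bigl(\frac1{12}-\frac{0.1924}{25}\Bigr)\tau^2\ge\frac{\tau^2}{14}.
\]

\smallskip
\noindent\underline{Step 3}. Put $L=2\lambda/\pi\ge1$ and $\zeta=\tau^2/(\tau^2+4)$. By \eqref{nu},
\[
\lambda^2\sigma\ge\frac\pi2\bigl(0.085\,L^2\tau^2+L(L-1)\bigr).
\]
Keeping only the first term in \eqref{pf}, we get $1/L\le1-\frac23\zeta$. If $\zeta\ge\frac34$, then $L\ge2$ and $\lambda^2\sigma\ge0.53\,\tau^2$. If $\zeta\le\frac34$, then $(1-\frac23\zeta)^2\le1-\zeta$, so
\[
L(L-1)\ge\frac{2\zeta}{3(1-\zeta)}=\frac{\tau^2}6 .
\]
In this case $\lambda^2\sigma\ge\frac\pi2(0.085+\frac16)\tau^2\ge0.395\,\tau^2\ge\tau^2/2.55$.
\end{proof}

Define the nonnegative forms
\begin{equation}\label{ND}
N_E[f]=\sum_{\ell\text{ odd},\,m}\int\nu_\ell|\tilde f_{\ell m}|^2\dm,\qquad D_E[f]=S_E[f]-N_E[f].
\end{equation}
By Theorem~\ref{T:identity}, $A_{b,E}\ge-N_E$.

\begin{theorem}\label{T:three}
Let $E>0$ and $f,g\in\Hh^{1/2}(\R^3)$. Then
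\begin{gather}
D_E[g]\ge\frac{\sqrt E}{3.55}\,\|g\|^2,\label{D}\\
\Theta_E[f]\le\frac{14}E\int\frac{|\check f_{\rm odd}|^2}{|R|^3}\,dR,\label{Th1}\\
\Theta_E[f]\le\frac{1.63}E\int|x|\,(|x|^2+E)\,|f|^2\,dx .\label{Th2}
\end{gather}
Moreover, for $0<\theta\le1$,
\begin{equation}\label{faddeev}
S_E[g]-N_E[f+g]\ge(1-\theta)D_E[g]-\frac1\theta\,\Theta_E[f].
\end{equation}
\end{theorem}

\begin{proof}
For \eqref{D}, write $g=g'+g''$, where $\tilde g''=(\nu_\ell/\lambda_\ell)\tilde g$ on odd waves and $\tilde g''=0$ on even waves. We use the identity
\[
\lambda-\nu=\lambda\Bigl(1-\frac\nu\lambda\Bigr)^2+\lambda^2\sigma\Bigl(\frac\nu\lambda\Bigr)^2 .
\]
Together with Lemma~\ref{L:sigma} and \eqref{hardy}, it gives
\[
D_E[g]\ge S_E[g']+\frac{\|\tau\tilde g''\|^2}{2.55}
\ge\sqrt E\Bigl(\|g'\|^2+\frac{\|g''\|^2}{2.55}\Bigr)\ge\frac{\sqrt E}{3.55}\,\|g\|^2 .
\]

For \eqref{Th1} and \eqref{Th2} we may assume that $f$ is odd and that the right side is finite. Let $u$ be an odd function for which $\tilde u$ has finitely many components, each of compact support. By \eqref{plancherel} and \eqref{hardy},
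\[
|\langle\tilde u,\tilde f\rangle|\le\bigl\||R|^{1/2}\check u\bigr\|\,\bigl\||R|^{-3/2}\check f\bigr\|
\le E^{-1/2}\|\tau\tilde u\|\,\bigl\||R|^{-3/2}\check f\bigr\| .
\]
By duality, $\|\tilde f/\tau\|^2\le E^{-1}\||R|^{-3/2}\check f\|^2$. Since $\Theta_E[f]\le14\|\tilde f/\tau\|^2$ by Lemma~\ref{L:sigma}, this proves \eqref{Th1}.

In the same way, \eqref{identity} and \eqref{hardy} give
\[
|\langle\tilde u,\lambda\tilde f\rangle|=|\langle u,S_Ef\rangle|
\le E^{-1/2}\|\tau\tilde u\|\,\bigl\||R|^{-1/2}(S_Ef)^{\vee}\bigr\| .
\]
The function $S_Ef$ is odd. By duality and \eqref{kato},
\[
\Theta_E[f]\le2.55\,\|\lambda\tilde f/\tau\|^2\le\frac{2.55}E\cdot\frac2\pi\int|x|\,|S_Ef|^2dx,
\]
which proves \eqref{Th2}.

Finally, for $z_1,z_2\in\mathbb C$ and $0\le\nu<\lambda$,
\[
\lambda|z_2|^2-\nu|z_1+z_2|^2\ge(1-\theta)(\lambda-\nu)|z_2|^2-\Bigl(\nu+\frac{\nu^2}{\theta(\lambda-\nu)}\Bigr)|z_1|^2 .
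\]
The last bracket is at most $\theta^{-1}\lambda\nu/(\lambda-\nu)$. Apply this with $z_1=\tilde f_{\ell m}(\tau)$ and $z_2=\tilde g_{\ell m}(\tau)$, taking $\nu=0$ on even waves. Integrating and summing, we obtain \eqref{faddeev}.
\end{proof}

For functions on $\R^6$, we write $N$, $D$ and $\Theta$ for the integrals over $y$ of $N_E$, $D_E$ and $\Theta_E$, taken in the variable $x$ with $E=|y|^2+\mu$.

\subsection{Exchange of the light fermions}

Let $N'$ be defined like $N$, but with $\nu_\ell^a$ in place of $\nu_\ell$ and with $(v,w)$ in place of $(x,y)$. Then $N'\ge0$ and $A_a\ge-N'$.

\begin{lemma}\label{L:light}
For every $\xi\in\Hh^{1/2}(\R^6)$,
\[
N'[\xi]\le0.06\int_{\R^6}|X|\,|\xi|^2,\qquad N'[\xi]\le0.08\,D[\xi].
\]
\end{lemma}

\begin{proof}
Fix $w$, let $f=\xi(\cdot,w)$, and let $f^{(1)}$ be the component of $f$ with $\ell=1$. By \eqref{small}, $\nu_1^a\le0.0231$, and $\nu_\ell^a\le0.0002$ for odd $\ell\ge3$. So by \eqref{plancherel} the contribution of this $w$ to $N'$ is at most
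\[
0.0231\int\frac{|\check f^{(1)}|^2}{|R|}\,dR+0.0002\int\frac{|\check f|^2}{|R|}\,dR .
\]
Let $v_0\in\R^3$ be arbitrary, and put $I=\int|v-v_0|\,|f|^2dv$. Translating $f$ does not change $|\check f|$, so the second integral is at most $\frac\pi2I$ by \eqref{kato}.

The first integral is at most $\frac2\pi\int|v|\,|f^{(1)}|^2dv$, again by \eqref{kato}. Let $\mathcal Y$ be a normalized harmonic of degree one. By Cauchy--Schwarz and \eqref{avg1},
\[
r\,\Bigl|\int_{\mathbb S^2}\overline{\mathcal Y(n)}\,f(rn)\,dn\Bigr|^2\le\frac75\int_{\mathbb S^2}|rn-v_0|\,|f(rn)|^2dn .
\]
Take the supremum over $\mathcal Y$ and integrate against $r^2dr$. This gives $\int|v|\,|f^{(1)}|^2dv\le\frac75I$. The contribution of $w$ is therefore at most
\[
\Bigl(0.0231\cdot\frac{14}{5\pi}+0.0002\cdot\frac\pi2\Bigr)I\le0.021\int|v-v_0|\,|f|^2dv .
\]

By \eqref{frames}, at fixed $w$ there are points $v_0$ and $v_1$ such that
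\[
|v-v_0|=\sqrt{\frac{1+a}{2a}}\,|X|\le2.8\,|X|,\qquad |v-v_1|=\sqrt{\frac{2+ab}2}\,|y|\le1.02\,|y| .
\]
The first choice gives the first assertion. The second gives $N'[\xi]\le0.022\int|y|\,|\xi|^2$, which is at most $0.08\,D[\xi]$ by \eqref{D}.
\end{proof}

\section{The exchange of two pairs}\label{S:pairs}

Let $\xi\in\Hh^{1/2}(\R^6)$, and let $f=S^{-1}B\xi$ and $\Q$ be as in \eqref{square}. For each $X$ the function $f$ is radial in $Y$, and we write $f=\Phi(X,|Y|^2)$. We also write $\Q=\int\Q(X)\,dX$, where $\Q(X)$ is the same expression as $\Q$ with the integrals taken in $Y$ only.

\begin{lemma}\label{L:pairs}
Fix $X$, and let $\kappa=\sqrt{|X|^2+\mu}$. Then
\begin{equation}\label{Q1}
\Q(X)\ge\kappa\int_{\R^3}|f|^2\,dY .
\end{equation}
If $\kappa=1$, and $\Phi'$ is the derivative of $\Phi$ in its second variable, then
\begin{equation}\label{Q2}
S^2\,|\Phi'(X,|Y|^2)|^2\le\frac{\Q(X)}{2\pi^2}\Bigl(\frac5{H^3}+\frac{3.45}{H^{5/2}}\Bigr),\qquad H=1+2|Y|^2 .
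\end{equation}
\end{lemma}

\begin{proof}
By scaling we take $\kappa=1$. Then $S^2=1+|Y|^2$, and the kernel of $B$ is $(2\pi^2)^{-1}(1+|Y|^2+|Y'|^2)^{-1}$. Put
\[
\psi(t)=\frac1{2\pi^2}\int e^{-t|Y|^2}\xi\,dY .
\]
Then
\begin{equation}\label{laplace}
B\xi=\int_0^\infty e^{-tS^2}\psi(t)\,dt,\qquad B[\xi]=2\pi^2\int_0^\infty e^{-t}|\psi(t)|^2dt .
\end{equation}
In particular $B\ge0$.

Let $W=S^{-1}+S^{-2}$. A direct integration gives $B(S^{-2})=(1+S)^{-1}=W^{-1}S^{-2}$. By the Schur test, $W^{1/2}BW^{1/2}\le1$. Since $B\ge0$, it follows that $\int W|B\xi|^2\le B[\xi]$. This inequality is \eqref{Q1}.

For \eqref{Q2}, apply Cauchy--Schwarz with the weight $t^{1/2}$ in \eqref{laplace}:
\[
|B\xi|^2\le\frac{\sqrt\pi}S\int_0^\infty t^{1/2}e^{-tS^2}|\psi|^2dt .
\]
Divide by $S$ and integrate in $Y$. We have
\[
\int_{\R^3}\frac{e^{-t|Y|^2}}{1+|Y|^2}\,dY=\frac{2\pi^{3/2}}{\sqrt t}\bigl(1-e(t)\bigr),
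\qquad e(t):=2\sqrt t\,e^t\int_{\sqrt t}^\infty e^{-u^2}du .
\]
It follows that
\[
\Q(X)\ge2\pi^2\int_0^\infty e(t)\,e^{-t}|\psi(t)|^2dt .
\]
The inequality $e^{s^2}\int_s^\infty e^{-u^2}du\ge(s+\sqrt{s^2+2})^{-1}$ for $s\ge0$, see \cite[7.1.13]{AS}, gives $1/e(t)\le1+(2t)^{-1/2}$. On the other hand,
\[
S\,\Phi'=-\int_0^\infty\Bigl(t+\frac1{2S^2}\Bigr)e^{-tS^2}\psi(t)\,dt,
\]
and $2S^2=H+1$. By Cauchy--Schwarz,
\[
S^2|\Phi'|^2\le\frac{\Q(X)}{2\pi^2}\int_0^\infty\Bigl(t+\frac1H\Bigr)^2\Bigl(1+\frac1{\sqrt{2t}}\Bigr)e^{-tH}dt
=\frac{\Q(X)}{2\pi^2}\Bigl(\frac5{H^3}+\frac{11}4\sqrt{\frac\pi2}\,\frac1{H^{5/2}}\Bigr).
\]
Since $\frac{11}4\sqrt{\pi/2}<3.45$, this proves \eqref{Q2}.
\end{proof}

By \eqref{Q1}, $\Q\ge0$. Hence $S[f]\le B[\xi]<\infty$, and $f\in\Hh^{1/2}(\R^6)$. We can now prove the central estimate.

\begin{theorem}\label{T:overlap}
If $\mathcal P\xi=\xi$, then $\Theta[f]\le0.65\,\Q$.
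\end{theorem}

\begin{proof}
We use the coordinates $(X,Z)$, where by \eqref{rot}
\[
Z=\frac y{\cos\vartheta}=Y+\delta X,\qquad dx\,dy=dX\,dZ .
\]
Let $f_0$ be the average of $f$ over the spheres $\{|Z|=r\}$ at fixed $X$, and let $f_1=f-f_0$. On each such sphere $S$ varies by a bounded factor, so $f_0$ and $f_1$ belong to $\Hh^{1/2}$. We estimate the two parts separately.

\smallskip
\noindent\underline{Step 1}: the part $f_0$.
Since $\mathcal Pf=f$, the function $f_0$ is even in $X$. Since $X=(x+\delta y)\cos\vartheta$, we can write $f_0=F(x+\delta y,|y|)$, with $F$ even in its first argument. The inverse Fourier transform of $f_0$ in $x$ is $e^{-i\delta R\cdot y}\check F(R,|y|)$. Its odd part in $R$ has modulus $|\sin(\delta R\cdot y)|\,|\check F|$.

We apply \eqref{Th1} with $E\ge|y|^2$, and then average over the direction of $y$:
\[
\Theta[f_0]\le14\,\delta^2\iint\frac{(R\cdot y)^2}{|y|^2|R|^3}\,|\check F(R,|y|)|^2\,dR\,dy
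=\frac{14\,\delta^2}3\iint\frac{|\check F|^2}{|R|}\,dR\,dy .
\]
By \eqref{kato}, the last integral is at most $\frac\pi{2\cos\vartheta}\int|X|\,|f_0|^2$. At fixed $X$, the map $f\mapsto f_0$ is an orthogonal projection. So \eqref{Q1} gives $\int|X|\,|f_0|^2\le\Q$, and
\begin{equation}\label{f0}
\Theta[f_0]\le\frac{7\pi\delta^2}{3\cos\vartheta}\,\Q\le0.276\,\Q .
\end{equation}

\smallskip
\noindent\underline{Step 2}: the part $f_1$.
By \eqref{Th2}, with $E\ge|Z|^2\cos^2\vartheta$,
\begin{equation}\label{f1a}
\Theta[f_1]\le\frac{1.63}{\cos^2\vartheta}\int J(X)\,dX,\qquad J(X)=\int\frac{|x|\,S^2}{|Z|^2}\,|f_1|^2\,dZ .
\end{equation}
Fix $X$. The quantities $J(X)$ and $\Q(X)$ scale in the same way, so we may assume that $\kappa=1$. Then $|X|\le1$.

By \eqref{rot}, $|x|\le\cos\vartheta+|Y|\sin\vartheta$. On a sphere $\{|Z|=r\}$, the values of $|Y|$ differ by at most $2\delta$. Let $Y$ be any point of such a sphere. The maximum of $|x|S^2$ over the sphere is then at most
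\[
\bigl(\cos\vartheta+(|Y|+2\delta)\sin\vartheta\bigr)\bigl(1+(|Y|+2\delta)^2\bigr)
\le1.47\,(1.06+0.19\,|Y|)\,(1+|Y|^2).
\]
Here we used $1+(\rho+2\delta)^2\le1.47(1+\rho^2)$. This holds for all $\rho$, because $4\delta^2<0.47\,(0.47-4\delta^2)$.

The function $f_1$ has mean zero on the sphere, and the first nonzero eigenvalue of the Laplacian on $\mathbb S^2$ is $2$. Moreover $Z\times\nabla_Zf=2\delta\,\Phi'\,X\times Y$. Therefore
\[
\int_{|Z|=r}|f_1|^2\le\frac12\int_{|Z|=r}|Z\times\nabla_Zf|^2=2\delta^2\int_{|Z|=r}|\Phi'|^2\,|X\times Y|^2 .
\]
Combining the last two displays and integrating in $r$, we obtain
\[
J(X)\le2.94\,\delta^2\int(1.06+0.19\,|Y|)\,S^2|\Phi'|^2\,\frac{|X\times Y|^2}{|Y+\delta X|^2}\,dY .
\]
By \eqref{avg2}, the average of the last quotient over the direction of $Y$ is at most $\frac23$. We now insert \eqref{Q2}, with $\rho=|Y|$ and $H=1+2\rho^2$. The radial integrals are
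\[
\int_0^\infty\frac{\rho^2d\rho}{H^3}=\frac\pi{32\sqrt2},\quad
\int_0^\infty\frac{\rho^2d\rho}{H^{5/2}}=\frac1{6\sqrt2},\quad
\int_0^\infty\frac{\rho^3d\rho}{H^3}=\frac1{16},\quad
\int_0^\infty\frac{\rho^3d\rho}{H^{5/2}}=\frac16 .
\]
They give
\[
\int_0^\infty(1.06+0.19\rho)\Bigl(\frac5{H^3}+\frac{3.45}{H^{5/2}}\Bigr)\rho^2d\rho<0.97 .
\]
Hence
\[
J(X)\le2.94\,\delta^2\cdot\frac23\cdot\frac{4\pi}{2\pi^2}\cdot0.97\,\Q(X)\le0.0447\,\Q(X).
\]
By \eqref{f1a}, we conclude that $\Theta[f_1]\le0.076\,\Q$.

\smallskip
Finally, $\Theta^{1/2}$ satisfies the triangle inequality. With \eqref{f0}, this gives
\[
\Theta[f]\le\bigl(\sqrt{0.276}+\sqrt{0.076}\bigr)^2\Q\le0.65\,\Q .\qedhere
\]
\end{proof}

\section{Stability of the $2+2$ system}\label{S:stab}

\subsection{The lower bound for the charges}

\begin{theorem}\label{T:lower}
If $\max\{a,b\}\le b_*$, then \eqref{main} holds for every charge $\xi$ and every $\mu>0$.
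\end{theorem}

\begin{proof}
By Section~\ref{S:jacobi}, it suffices to take $b=b_*$ and to prove that $\mathfrak t[\xi]\ge\frac{\sqrt\mu}{100}\|\xi\|^2$ on $\Hh^{1/2}(\R^6)$. By Lemma~\ref{L:jacobi}, we may treat odd and even functions separately.

\smallskip
\noindent\underline{Case $\mathcal P\xi=-\xi$}. The last term of \eqref{t} is $B[\xi]\ge0$. By Lemma~\ref{L:light} and \eqref{D},
\[
\mathfrak t[\xi]\ge D[\xi]-N'[\xi]\ge0.92\,D[\xi]\ge\frac{\sqrt\mu}4\,\|\xi\|^2 .
\]

\smallskip
\noindent\underline{Case $\mathcal P\xi=\xi$}. Let $f=S^{-1}B\xi$ and $g=\xi-f$. By \eqref{t} and \eqref{square},
\[
\mathfrak t[\xi]\ge\Q+S[g]-N[f+g]-N'[f+g].
\]
By \eqref{faddeev} with $\theta=0.78$, and by Theorem~\ref{T:overlap},
\[
S[g]-N[f+g]\ge0.22\,D[g]-0.84\,\Q .
\]
By Lemma~\ref{L:light} and \eqref{Q1},
\[
N'[f+g]\le2N'[f]+2N'[g]\le0.12\,\Q+0.16\,D[g].
\]
Combining these estimates with \eqref{Q1} and \eqref{D}, we obtain
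\[
\mathfrak t[\xi]\ge0.04\,\Q+0.06\,D[g]
\ge\sqrt\mu\Bigl(\frac{\|f\|^2}{25}+\frac{\|g\|^2}{60}\Bigr)\ge\frac{\sqrt\mu}{85}\,\|\xi\|^2 .\qedhere
\]
\end{proof}

\subsection{The Hamiltonian and the sharpness of the range}

\begin{theorem}\label{T:stability}
Let $\alpha\in\R$. If $\max\{a,b\}\le b_*$, then $F_\alpha$ is closable and $F_\alpha\ge-10^4(\min\{\alpha,0\})^2$. If $\max\{a,b\}>b_*$, then $F_\alpha$ is unbounded from below.
\end{theorem}

\begin{proof}
\underline{The lower bound}. Let $\max\{a,b\}\le b_*$. By \eqref{F} and \eqref{main}, $F_\alpha(\Psi)\ge-\mu\|\Psi\|^2$ whenever $\sqrt\mu\ge-100\alpha$. Now take the infimum of these $\mu>0$.

\smallskip
\noindent\underline{Closability}. Fix $\mu$ with $\sqrt\mu>100|\alpha|$, and let $T'=T_\mu+\alpha\|\cdot\|^2$. By \eqref{main}, $T'$ dominates a positive multiple of $\|\cdot\|^2$. Suppose that $\Psi_n=\varphi_n+G_\mu\xi_n$ tends to zero in $L^2$ and that $F_\alpha(\Psi_n-\Psi_{n'})\to0$ as $n,n'\to\infty$. By \eqref{F}, $\varphi_n$ converges to some $\varphi$ in $\Hh^1$. Also, $\xi_n$ is a Cauchy sequence for $T'$, so it converges to some $\xi$ in $L^2$. The operator $G_\mu$ is bounded on $L^2$, and therefore $G_\mu\xi=-\varphi$.

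Thus, in position variables, $(h+\mu)G_\mu\xi$ belongs to $H^{-1}$. It is also a sum of four $L^2$ densities, carried by four distinct subspaces of codimension three. Test functions that vanish near these subspaces are dense in $H^1$, so this distribution is zero. Hence $\xi=0$ and $\varphi=0$.

Now let $\zeta\in C_c^\infty(\R^9)$. Each exchange operator in \eqref{T} maps $\zeta$ to a bounded function that has bounded support in six variables and decays like the inverse square of the other three. Such a function is in $L^2$. Hence the sesquilinear form $T'(\zeta,\xi_n)$ tends to zero. These $\zeta$ are dense for $T'$, and $(\xi_n)$ is Cauchy for $T'$, so $T'(\xi_n)\to0$. It follows that $F_\alpha(\Psi_n)\to0$.

\smallskip
\noindent\underline{Instability}. By symmetry we may assume that $b>b_*$. Then $\nu_1^b(\tau)>\lambda_1(\tau)$ for small $\tau$. By Theorem~\ref{T:identity} and density, there is $u\in C_c^\infty(\R^3)$ with $S_1[u]+A_{b,1}[u]<0$. Choose a nonzero $\chi\in C_c^\infty(\R^6)$. In the variables $(\Pi,x,y)$ of Section~\ref{S:jacobi}, set
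\[
\xi^\ve=\ve^{-3}\chi(\Pi/\ve,y/\ve)\,u(x).
\]
As $\ve\to0$, the square root and the term with $\xi_{21}$ in $T_1(\xi^\ve)$ together converge to a positive multiple of $S_1[u]+A_{b,1}[u]$. In the other two terms the integrand is $O(\ve^{-6})$. It is supported where $\Pi$, $q_1$ and $q_2$ are $O(\ve)$ and $p_2$ is bounded, so these terms are $O(\ve^3)$. Hence $T_1(\xi)<0$ for some charge $\xi$.

A unitary dilation of $\xi$ gives a charge $\xi_\mu$ with $T_\mu(\xi_\mu)=\sqrt\mu\,T_1(\xi)$. For all large $\mu$, the nonzero function $\Psi=G_\mu\xi_\mu$ then satisfies $F_\alpha(\Psi)\le-\mu\|\Psi\|^2$.
\end{proof}

This completes the proof of Theorem A.

\section{Appendix}\label{S:app}

\subsection{Bessel identities}\label{S:bessel}

Let $E>0$. The Kontorovich--Lebedev transform
\[
\phi\longmapsto\int_0^\infty K_{i\tau}(\sqrt E\,r)\,\phi(r)\,\frac{dr}r
\]
extends from $C_c^\infty(0,\infty)$ to a unitary map of $L^2(dr/r)$ onto $L^2(d\mathfrak m)$; see \cite[Chapter~2]{Ya}. In the variable $\log r$, the operator \eqref{K} is a Schr\"odinger operator on $\R$ with a smooth positive potential. It is therefore essentially self-adjoint on $C_c^\infty$. By Bessel's equation, the transform carries it to multiplication by $\tau^2$.

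Let $r,r'>0$ and $0<\gamma<\pi$. Put $z=\cos\gamma$ and $\varrho^2=r^2+r'^2-2rr'z$. By \cite[6.794]{GR},
\[
\int_0^\infty K_{i\tau}(r)K_{i\tau}(r')\cosh((\pi-\gamma)\tau)\,d\tau=\frac\pi2K_0(\varrho).
\]
For every $0\le\ve<\pi/2$ one has $|K_{i\tau}(r)|\le e^{-\ve\tau}K_0(r\cos\ve)$, so we may differentiate in $z$ under the integral. Since $\partial_z(\varrho^{-n}K_n(\varrho))=rr'\varrho^{-n-1}K_{n+1}(\varrho)$, we obtain
\begin{equation}\label{KK}
\begin{aligned}
\int_0^\infty K_{i\tau}(r)K_{i\tau}(r')\,\Omega(z,\tau)\dm&=\frac{rr'K_1(\varrho)}{\pi\varrho},\\
\int_0^\infty K_{i\tau}(r)K_{i\tau}(r')\,\partial_z\Omega(z,\tau)\dm&=\frac{(rr')^2K_2(\varrho)}{\pi\varrho^2}.
\end{aligned}
\end{equation}

\subsection{The critical parameters}

The increasing function $(\tan\omega-\omega)/\sin^2\omega$ is less than $1.568$ at $\omega=1.198$, and greater than $1.573$ at $\omega=1.199$. Hence, for $b=b_*$ and $a=1-b_*$,
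\begin{equation}\label{num1}
1.198<\omega_*<1.199,\quad \tan\omega_*<2.565,\quad 0.9313<b<0.9317,\quad 0.0683<a<0.0687 .
\end{equation}
For the angle in \eqref{rot}, this gives
\begin{equation}\label{num2}
\delta^2<0.0369,\qquad \sin\vartheta<0.189,\qquad 0.9644<\cos^2\vartheta<0.965 .
\end{equation}

\subsection{Two spherical averages}

\begin{lemma}
Let $e\in\mathbb S^2$ and $\ve\ge0$, and let $\mathcal Y$ be a spherical harmonic of degree one with $\int_{\mathbb S^2}|\mathcal Y|^2=1$. Then
\begin{gather}
\int_{\mathbb S^2}\frac{|\mathcal Y(n)|^2}{|n-\ve e|}\,dn\le\frac75,\label{avg1}\\
\frac1{4\pi}\int_{\mathbb S^2}\frac{|e\times n|^2}{|n-\ve e|^2}\,dn\le\frac23 .\label{avg2}
\end{gather}
\end{lemma}

\begin{proof}
Since $|n-\ve e|=\ve|n-\ve^{-1}e|$, the case $\ve>1$ follows from the case $\ve<1$. The case $\ve=1$ follows by Fatou's lemma. So let $\ve<1$.

We have $|n-\ve e|^{-1}=\sum\ve^\ell P_\ell(n\cdot e)$, and $|\mathcal Y|^2$ contains only harmonics of degree $0$ and $2$. The integral in \eqref{avg1} therefore equals $1+\ve^2\int|\mathcal Y|^2P_2(n\cdot e)\,dn$. The last integral is a quadratic form in $\mathcal Y$ with eigenvalues $\frac25,-\frac15,-\frac15$. This proves \eqref{avg1}.

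For \eqref{avg2}, put $n\cdot e=\cos\theta$. Then $|n-\ve e|^{-2}=\sum_{j\ge0}\ve^j\sin((j+1)\theta)/\sin\theta$, and the average equals
\[
\frac12\sum_{j\ge0}\ve^{j}\int_0^\pi\sin^2\theta\,\sin((j+1)\theta)\,d\theta
=\frac23-\sum_{j\ge1}\frac{2\,\ve^{2j}}{(2j-1)(2j+1)(2j+3)}\le\frac23 .\qedhere
\]
\end{proof}

\section*{Declarations}

\noindent\textbf{Use of AI.} This paper was written by Claude, an AI system developed by Anthropic.

\end{document}
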